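\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Mod}{mod}
\DeclareMathOperator{\St}{St}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\epsilon}

\begin{document}
\title[Topological types of Loewner spaces]{The topological types of Loewner spaces and of Euclidean sets supporting Poincar\'e inequalities}
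\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A compact metrizable space is homeomorphic to an Ahlfors regular Loewner space of Hausdorff dimension greater than two if and only if it is a finite-dimensional Peano continuum with the disjoint arcs property. Every such continuum of topological dimension $n$ embeds in $\R^{2n+1}$ as a set which is Ahlfors regular and supports a $1$-Poincar\'e inequality for the Euclidean metric and Lebesgue measure. With a planar counterpart, this determines the topological types of all compact Euclidean sets that are Loewner for Lebesgue measure. It also determines which boundaries of hyperbolic groups are homeomorphic to Loewner spaces.
\end{abstract}

\maketitle

\section{Introduction}

A Poincar\'e inequality is a quantitative form of connectedness. Since the work of Heinonen and Koskela \cite{HK} and Cheeger \cite{Ch} it has been the standard hypothesis for first-order calculus and quasiconformal geometry on metric spaces. Much less is known about what it implies for the topology of the space. The available examples include:
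\begin{itemize}
\item manifolds, with Riemannian, sub-Riemannian or rougher metrics \cite{HK}, \cite{Se}, \cite{EL},
\item the one-dimensional spaces of Bourdon--Pajot \cite{BP} and Laakso \cite{La},
\item the spaces of Hanson--Heinonen \cite{HH}, Cheeger--Kleiner \cite{CK} and Kleiner--Schioppa \cite{KS},
\item Sierpi\'nski carpets and their higher-dimensional relatives \cite{MTW}, \cite{EG1}, \cite{EG2}, \cite{CE}.
\end{itemize}
In each case the topological type comes from a particular construction.

The last item begins with a paper of Mackay, Tyson and Wildrick \cite{MTW}. They asked whether a doubling space with a Poincar\'e inequality can be homeomorphic to the Sierpi\'nski carpet, and whether it can be a Euclidean set without manifold points. They answered both questions with planar carpets of positive area. Behind their two questions stand two general ones.

\begin{question}\label{Q1}
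Which compact spaces are homeomorphic to Loewner spaces?
\end{question}

\begin{question}\label{Q2}
Which compact spaces are homeomorphic to subsets of some $\R^N$ that are Loewner for the Euclidean metric and Lebesgue measure?
\end{question}

We answer Question \ref{Q2} completely, and Question \ref{Q1} for Loewner spaces of Hausdorff dimension greater than two. Our terminology is as follows.

\begin{definition}
A metric measure space $(X,d,\mu)$ supports a \emph{$p$-Poincar\'e inequality} if there are $C,\lambda\ge1$ such that
\begin{equation}\label{PI}
\frac1{\mu(B)}\int_B|u-u_B|\,d\mu\le C\diam(B)\Bigl(\frac1{\mu(\lambda B)}\int_{\lambda B}g^p\,d\mu\Bigr)^{1/p}
\end{equation}
for all balls $B$, all continuous $u$ and all upper gradients $g$ of $u$. Here $u_B$ is the mean of $u$ on $B$. For $Q>1$, a \emph{$Q$-Loewner space} is a compact Ahlfors $Q$-regular space with more than one point that supports a $Q$-Poincar\'e inequality. A \emph{Poincar\'e set} in $\R^N$, $N\ge2$, is a compact set of positive volume which, with the Euclidean metric and Lebesgue measure, is Ahlfors $N$-regular and supports a $1$-Poincar\'e inequality.
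\end{definition}

Thus Poincar\'e sets in $\R^N$ are $N$-Loewner. By a \emph{Peano continuum} we mean a compact, connected, locally connected metrizable space with more than one point. It has the \emph{disjoint arcs property} if any two paths in it can be uniformly approximated by paths with disjoint images. By a theorem of Krupski and Patkowska \cite{KP}, this holds exactly when there are no local cut points and no nonempty open subset embeds in the plane.

\begin{theorem}\label{thmA}
For a compact metrizable space $X$ the following are equivalent:
\begin{enumerate}
\item[(a)] $X$ is homeomorphic to a $Q$-Loewner space for some $Q>2$,
\item[(b)] $X$ is a finite-dimensional Peano continuum with the disjoint arcs property,
\item[(c)] $X$ has finite topological dimension $n\ge1$ and, for every $N\ge 2n+1$, is homeomorphic to a Poincar\'e set in $\R^N$.
\end{enumerate}
The regularity and Poincar\'e constants in \textup{(c)} can be taken to depend only on $N$.
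\end{theorem}

The number $2n+1$ cannot be lowered, since the $n$-dimensional Menger compactum satisfies (b) and does not embed in $\R^{2n}$.

\begin{theorem}\label{thmB}
A compact subset of the plane is homeomorphic to a Loewner space if and only if it is a Peano continuum without local cut points. In that case it is homeomorphic to a Poincar\'e set in $\R^2$.
\end{theorem}

Together these theorems answer Question \ref{Q2}.

\begin{corollary}\label{corA}
A compact metrizable space is homeomorphic to an $N$-Loewner subset of $\R^N$, for some $N\ge2$, if and only if it is a finite-dimensional Peano continuum without local cut points which either is planar or has no nonempty planar open subset.
\end{corollary}

The next consequence may be unexpected even for the $3$-sphere.

\begin{corollary}\label{corB}
Every compact connected topological $n$-manifold with $n\ge3$, and the $n$-dimensional Menger compactum for every $n\ge1$, is homeomorphic to a Poincar\'e set in $\R^{2n+1}$. If $X$ is any finite-dimensional Peano continuum, then $X\times[0,1]^2$ is homeomorphic to a Poincar\'e set.
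\end{corollary}

Indeed, all these spaces satisfy condition (b). The question about carpets in \cite{MTW} was motivated by boundaries of hyperbolic groups, and for those Question \ref{Q1} has a complete answer.

\begin{corollary}\label{corC}
The boundary of a nonelementary hyperbolic group is homeomorphic to a Loewner space if and only if it is connected and has no local cut points. In that case it is homeomorphic either to $\Sph^2$ or to a Poincar\'e set.
\end{corollary}

Since a $Q$-Loewner space has topological dimension at most $Q$, Theorem \ref{thmA} settles Question \ref{Q1} for all spaces of dimension at least three. For example, a $2$-sphere glued to a $3$-ball along an arc has no local cut points but carries no Loewner metric. We do not settle Question \ref{Q1} for nonplanar continua of dimension at most two that have a planar open subset. Our homeomorphisms also need not be quasisymmetric for a given metric; there are further obstructions to that \cite{AE}.

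The Poincar\'e inequality is known to restrict the geometry of Euclidean sets severely \cite{Ch}, \cite{Az}. In the other direction, Hyde, Villa and Violo \cite{HVV} enlarge any uniformly rectifiable set to a set with a Poincar\'e inequality. Our problem is to prescribe the topology of the whole set. The sets of \cite{MTW}, \cite{EG1}, \cite{EG2} are complements of small, mutually separated holes. We remove instead thin neighborhoods of polyhedra of codimension at least two, attached to the earlier holes. These have very little surface area, so they hardly affect isoperimetric inequalities; compare the isoperimetric method of \cite{EG2}. The main task is to show that such holes can produce every topological type in (b).

For this we borrow two ideas from geometric topology. One is the construction of monotone maps that raise dimension, developed for manifolds and related spaces in \cite{Kel}, \cite{Wa}, \cite{Be}, \cite{BFM} and applied to Riemannian metrics in \cite{FO}. The other is the trading of $1$-handles for $3$-handles \cite{Wall}. We prove the forms of both that we need.

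\subsection{Outline of the paper}
Section \ref{sec:prelim} collects the results we quote. Section \ref{sec:drill} defines the sets and verifies their Poincar\'e inequality. Section \ref{sec:nec} proves that (a) implies (b) in Theorem \ref{thmA}. Section \ref{sec:suff} proves that (b) implies (c), using two propositions whose proofs occupy sections \ref{sec:fill} and \ref{sec:carve}. That (c) implies (a) is immediate. Theorem \ref{thmB} and Corollary \ref{corC} are proved in section \ref{sec:planar}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Basic definitions and notation}
We write $|F|$ for Lebesgue measure and $\cH^s$ for Hausdorff measure. Outside section \ref{sec:nec}, constants in $O(\cdot)$ and $\lesssim$ depend only on $N$. Maps are continuous, graphs are finite, and triangulations are rectilinear. A \emph{track} of a homotopy $H$ is a path $H(s,\cdot)$.

A \emph{smooth domain} is a compact connected $N$-dimensional $C^\infty$ submanifold $Y\subset\R^N$ with boundary. Its inner metric satisfies $d_Y(y,y')\le2|y-y'|$ when $|y-y'|$ is small enough. The nearest point map $\Pi$ retracts a neighborhood of $Y$ onto $Y$.

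\subsection{Poincar\'e inequalities and moduli of curve families}
Loewner spaces are quasiconvex and have no local cut points \cite{HK}, \cite{Ko}. In particular they are finite-dimensional Peano continua. We write $\Mod_p(\Gamma;m)$ for the $p$-modulus of a curve family with respect to a measure $m$, and $\Gamma_{xy}$ for the family of rectifiable curves from $x$ to $y$.

\begin{theorem}[Keith {\cite[Theorem 2]{Ke}}]\label{keith}
For a complete doubling space $(X,d,\mu)$ and $p\ge1$, each of the following is quantitatively equivalent to the $p$-Poincar\'e inequality:
\begin{enumerate}
\item[(i)] \eqref{PI} holds for Lipschitz $u$, with $g$ the pointwise Lipschitz constant $\Lip u$,
\item[(ii)] for some $C$ and all $x\ne y$ we have $\Mod_p(\Gamma_{xy};\mu_{xy})\ge C^{-1}d(x,y)^{1-p}$, where $\mu_{xy}$ is the restriction to $B(x,Cd(x,y))\cup B(y,Cd(x,y))$ of
\[
\Bigl(\frac{d(x,z)}{\mu(B(x,d(x,z)))}+\frac{d(y,z)}{\mu(B(y,d(y,z)))}\Bigr)\,d\mu(z).
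\]
\end{enumerate}
\end{theorem}

\begin{theorem}[Ambrosio--Di Marino--Savar\'e \cite{ADS}]\label{ads}
Let $m$ be a finite Borel measure on a compact metric space, let $1<p<\infty$, and let $\Gamma$ be a Borel family of nonconstant rectifiable curves with $\Mod_p(\Gamma;m)>0$. There are a random curve $\gamma\in\Gamma$ and $h\in L^{p/(p-1)}(m)$ such that $\mathbb E\int_\gamma g\,ds=\int gh\,dm$ for all Borel $g\ge0$.
\end{theorem}

\subsection{Facts from topology}\label{subsec:top}
Every Peano continuum has a compatible geodesic metric \cite{Bi}. A one-dimensional Peano continuum with the disjoint arcs property is homeomorphic to the Menger curve; this is Anderson's theorem in the form given in \cite{Be}.

From piecewise linear (PL) topology we use general position and two standard facts \cite{RS}, \cite{Wi}. A PL disc of codimension at least three in $\R^N$ is flat, and so has a PL product neighborhood. Over a small cube inside a top-dimensional simplex of its target, a simplicial map is PL equivalent to the projection of a product, compatibly with all subcomplexes of its domain.

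\section{Definition and basic properties of drilled sets}\label{sec:drill}

\subsection{Drilling along a submanifold}
Fix a closed convex set $\Lambda\subset[0,\infty)\times[1,\infty)$ with smooth boundary which agrees with this quadrant outside $[0,1)\times[1,2)$. Its inner normals have nonnegative components.

Let $Y\subset\R^N$ be a smooth domain, $N\ge2$. A \emph{core} for $Y$ is an embedded smooth submanifold $S\subset\R^N$ without boundary, of codimension $j\ge2$, such that $\overline S\cap Y=S\cap Y$ and the normal of $\partial Y$ is tangent to $S$ along $S\cap\partial Y$. Let $b$ be the signed distance to $\partial Y$, positive inside, and let $\tau=\dist(\cdot,S)$. Put
\[
Y(S,t)=\{x\in Y:(b(x)/t,\tau(x)/t)\in\Lambda\}.
\]
This is $Y$ with a tube of radius $t$ removed and the corner rounded.

We call a smooth domain $Y$ \emph{good below scale $s$} if, for every ball $B=B(x,r)$ with $x\in Y$ and $r\le s$, and every Borel set $F\subset Y$,
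\begin{gather}
|Y\cap B|\ge c_0r^N,\label{good1}\\
\min\{|F\cap B|,|(Y\setminus F)\cap B|\}\le C_0\,r\,\cH^{N-1}(\partial F\cap\Int Y\cap\lambda_0B).\label{good2}
\end{gather}
The constants $c_0>0$ and $C_0,\lambda_0\ge1$ depend only on $N$. They are chosen so that the closed unit ball is good below scale $4$ and the next lemma holds.

\begin{lemma}\label{local}
For every $Y$ and every core $S$ there is $s>0$ such that, for all small $t$, the set $Y(S,t)$ is a smooth domain and is good below scale $s$. Moreover $|Y\setminus Y(S,t)|$ and $\cH^{N-1}(\partial Y(S,t)\setminus\partial Y)$ tend to zero with $t$.
\end{lemma}

\begin{proof}
Near $p\in S\cap\partial Y$ choose normal coordinates $z\in\R^j$ for $S$, so that $|z|=\tau$. Since $\nabla b(p)$ is tangent to $S$, we can complete $(b,z)$ to a chart whose differential at $p$ is orthogonal. This chart is $2$-bi-Lipschitz near $p$, and it identifies $Y(S,t)$ with the dilate by $t$ of the model
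\[
\{(x_1,z,y)\in\R\times\R^j\times\R^{N-j-1}:(x_1,|z|)\in\Lambda\}.
\]
Near the other points of $Y$ we similarly get, for small $t$, one of the models $\{|z|\ge1\}$, a half-space, or $\R^N$. Finitely many such charts, independent of $t$, cover $Y$.

Each model is the closure of a uniform domain. For the first, take two points at distance $\ell$, and increase $x_1$ and $|z|$ by $\ell$ at both. Then interpolate linearly in $(x_1,|z|,y)$ and along a great circle in $z/|z|$, which is possible as $j\ge2$. The second model is treated in the same way. Uniform domains satisfy \eqref{good1} and a $1$-Poincar\'e inequality \cite{BS}, hence \eqref{good2}, at all scales. There are finitely many models, and these inequalities are invariant under dilation. So they pass to $Y(S,t)$ below a scale $s$ fixed by the Lebesgue number of the charts, with constants depending only on $N$.

In the charts, the volume removed is at most a constant times $t^j$, and the new boundary area at most a constant times $t^{j-1}$. Finally $Y(S,t)$ is connected for small $t$. Indeed, by \eqref{good2} its components are at least $s$ apart, while it converges to the connected set $Y$ in the Hausdorff metric.
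\end{proof}

Put $\theta_0=2^{-N-2}c_0$ and $\eps_0=\theta_0/(4C_0)$.

\begin{definition}
An \emph{admissible sequence} is a finite or infinite sequence of smooth domains $Y_k$ and numbers $s_k>0$ with the following properties. The domain $Y_0$ is the closed unit ball and $s_0=4$. Each $Y_{k+1}$ has the form $Y_k(S_k,t_k)$ and is good below scale $s_{k+1}\le s_k/2$, and
\begin{equation}\label{adm}
|Y_k\setminus Y_{k+1}|\le\eps_0s_{k+1}^N,\qquad\cH^{N-1}(\partial Y_{k+1}\setminus\partial Y_k)\le\eps_0s_{k+1}^{N-1}.
\end{equation}
\end{definition}

In Lemma \ref{local} the scale $s$ does not depend on $t$. Hence \emph{a finite admissible sequence can be prolonged along any core, with any sufficiently small $t$.}

\begin{proposition}\label{poincare}
The intersection $Y_\infty$ of an admissible sequence is a Poincar\'e set, with constants depending only on $N$.
\end{proposition}

\begin{proof}
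Fix $l$ and a ball $B=B(x,r)$ with $x\in Y_l$ and $r\le4$. Let $k\le l$ be the largest index with $r\le s_k$. Summing \eqref{adm} from $k$ to $l-1$ gives
\[
|Y_k\setminus Y_l|\le2\eps_0r^N,\qquad\cH^{N-1}(\partial Y_l\setminus\partial Y_k)\le2\eps_0r^{N-1}.
\]
Apply \eqref{good1} and \eqref{good2} in $Y_k$. We obtain $|Y_l\cap B|\ge c_0r^N/2$ and, for $F\subset Y_l$,
\begin{equation}\label{weak}
\min\{|F\cap B|,|(Y_l\setminus F)\cap B|\}\ge\theta_0r^N\ \Longrightarrow\ \cH^{N-1}(\partial F\cap\Int Y_l\cap\lambda_0B)\ge2\eps_0r^{N-1}.
\end{equation}
Letting $l\to\infty$ in the first estimate shows that $Y_\infty$ is Ahlfors $N$-regular.

We improve \eqref{weak} by the usual boxing argument. Let $r\le2$, and let $F\subset Y_l$ be relatively open with $|F\cap B|\le\frac12|Y_l\cap B|$. Fix $y\in F\cap B$ and put $r_i=2^{1-i}r$. The inequality $|(Y_l\setminus F)\cap B(y,r_i)|\ge\theta_0r_i^N$ holds for $i=0$ and fails for large $i$. For the last $i$ at which it holds,
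\[
|F\cap B(y,r_i)|\ge(c_0/2-\theta_0)r_{i+1}^N\ge\theta_0r_i^N.
\]
So \eqref{weak} applies to $B(y,r_i)$. The $5r$-covering lemma for the balls $B(y,\lambda_0r_i)$ yields
\[
|F\cap B|\lesssim r\,\cH^{N-1}(\partial F\cap\Int Y_l\cap3\lambda_0B).
\]

Let $u$ be Lipschitz on $\R^N$, with median $m$ on $Y_l\cap B$. Apply the last estimate to $Y_l\cap\{u>t\}$ for $t>m$ and to $Y_l\cap\{u<t\}$ for $t<m$. By the coarea formula,
\[
\int_{Y_l\cap B}|u-m|\lesssim r\int_{Y_l\cap3\lambda_0B}|\nabla u|.
\]
For $x\in Y_\infty$ we let $l\to\infty$ and get $\inf_m\int_{Y_\infty\cap B}|u-m|\lesssim r\int_{Y_\infty\cap3\lambda_0B}|\nabla u|$. Every Lipschitz function on $Y_\infty$ extends to such a $u$, and $|\nabla u|=\Lip(u|_{Y_\infty})$ at each density point of $Y_\infty$ where $u$ is differentiable. Theorem \ref{keith}(i) finishes the proof.
\end{proof}

\subsection{Drilling out a polyhedron}
A polyhedron of codimension at least two can be removed one simplex at a time, however complicated it is.

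\begin{lemma}\label{poly}
Let $Y$ be the last term of a finite admissible sequence, and let $\delta>0$. There are a compact PL $N$-manifold $A\subset\R^N$ and a homeomorphism $\psi:Y\to A$, moving points less than $\delta$, with the following property. Let $\cS$ be a triangulation of $A$, let $P$ be a subcomplex of dimension at most $N-2$, and let $K$ be a compact subset of $\Omega=\Int A\setminus P$. Then there exist
\begin{itemize}
\item a compact set $M$ with $K\subset M\subset\Omega$,
\item a retraction $r:\Omega\to M$ mapping each open simplex of $\cS$ in $\Omega$ into itself, and
\item a diffeomorphism $\Phi$ of $\R^N$ moving points less than $\delta$,
\end{itemize}
such that the sequence prolongs to a finite admissible sequence ending with $\Phi(M)$.
\end{lemma}

\begin{proof}
Let $b_1$ be the piecewise affine interpolation of $b$ on a finely scaled copy of a fixed periodic triangulation of $\R^N$, with no vertex on $\partial Y$. Put $A=\{b_1\ge0\}$. Near $\partial Y$, both $b_1-b$ and its gradient are as small as we wish. So $b_1$ increases with slope at least $1/2$ along the normals of $\partial Y$, and $\partial A$ is a graph of small height over $\partial Y$. This gives $\psi$.

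Subdivide $\cS$ so that $b_1$ is affine on its simplices. Call a smooth vector field on an open subset of $\Int A$ \emph{tangent} if it is tangent to every open simplex. Flows of tangent fields preserve open simplices, and tangent fields can be glued by partitions of unity. Near a point of an open simplex $S$, constant fields parallel to $S$ are tangent. So is the field $z$ whose value at $x$ is $x$ minus its orthogonal projection to the affine hull of $S$.

\smallskip\noindent\textbf{Initial step.}
Choose a small $\theta>0$ such that $b_1>3\theta$ on $K$ and no vertex of $\cS$ lies in $\{0<b_1<3\theta\}$. Then $b_1$ is nonconstant on each open simplex meeting this region. Gluing constant fields and normalizing gives a tangent field $\xi$ there with $\xi b_1=1$. If $b_2$ is a fine enough mollification of $b_1$, then $|b_2-b_1|<\theta/4$, and $\xi b_2>0$ on $\{\theta/2\le b_1\le2\theta\}$. Put $M=\{b_2\ge\theta\}$. Its boundary is transverse to all open simplices, and following $\xi$ until it enters $M$ retracts $\Int A$ onto $M$. Also $\partial M$ is a smooth graph of small height over $\partial Y$. So there is a diffeomorphism $\Phi$ with $\Phi(M)=Y$ which moves points less than $\delta/2$.

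\smallskip\noindent\textbf{Inductive step.}
We treat the open simplices of $P$ in order of increasing dimension, updating $M$, $\Phi$ and $Y=\Phi(M)$. Assume that $\partial M$ is transverse to all open simplices and that $M$ misses those already treated. Let $S$ be the next one; if it misses $M$ we skip it. Its proper faces miss $M$, so $\overline S\cap M=S\cap M$.

Let $\nu$ be the inner normal of $\partial Y$. By transversality there is a vector field $w$ tangent to $\partial Y$ such that $\nu+w$ is tangent to $\Phi(S)$ along $\Phi(S)\cap\partial Y$. Let $\phi_s$ be its flow. In collar coordinates consider
\[
(p,b)\mapsto(\phi_{-b\chi(b)}(p),b),
\]
where $\chi$ is a cutoff with $\chi(0)=1$ and very small support. This diffeomorphism of $\R^N$ preserves $Y$, moves points as little as we wish, and sends $\nu+w$ to $\nu$. After composing $\Phi$ with it, $\Phi(S)$ is a core for $Y$.

Now let $b$ and $\tau$ denote the functions defining $Y(\Phi(S),t)$, pulled back by $\Phi$. Near $S$, the smooth function $\tau^2$ is a positive definite quadratic form in $z$, with coefficients varying along $S$, up to terms of order three. Hence the derivative of $\tau$ along $z/|z|$ is bounded below by a positive constant, while its derivatives parallel to $S$ tend to zero with $z$. Near points of $S\cap\Int M$ use the field $z/|z|$. Near points of $S\cap\partial M$ add to it a large constant field parallel to $S$ that increases $b$. Gluing and normalizing, we get a tangent field $\xi$, defined off $S$ in a neighborhood of $S\cap M$, with $\xi\tau=1$, and with $\xi b>0$ where $|b|$ is small.

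For small $t$ put $M'=\Phi^{-1}(Y(\Phi(S),t))$. It contains $K$, and $\Phi(M')$ prolongs the admissible sequence. The field $\xi$ points strictly into $M'$ along $\partial M'$ wherever $\tau\le3t$. Thus $\partial M'$ is transverse to all open simplices. A flow line starting in $M\setminus(S\cup M')$ stays in $M$ and enters $M'$ transversally by the time $\tau=2t$. This retracts $M\setminus S$ onto $M'$, preserving open simplices.

Replace $M$ by $M'$ and continue. The composition of all the retractions is $r$.
\end{proof}

\section{Necessity of the disjoint arcs property}\label{sec:nec}

Bonk and Kleiner \cite{BK} showed that a Loewner $2$-sphere has $Q=2$. The following is a local form of that obstruction. It proves that (a) implies (b) in Theorem \ref{thmA}.

\begin{proposition}\label{necessity}
A $Q$-Loewner space $(X,d,\mu)$ with $Q>2$ has the disjoint arcs property.
\end{proposition}

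\begin{proof}
Put $q=Q/(Q-1)<2$. Given two paths, approximate them by two fine chains of points, which we call nodes. We may take all nodes distinct. Join consecutive nodes $x,y$ of each chain by independent random curves, using Theorems \ref{keith}(ii) and \ref{ads} with $p=Q$ and $m=\mu_{xy}$. Let $h_{xy}$ be the corresponding densities. Each curve almost surely has zero length outside the support of $\mu_{xy}$, so it stays within $(C+1)d(x,y)$ of $x$. Concatenation gives independent random paths $\gamma_1,\gamma_2$ which are uniformly close to the given ones. We show that they are almost surely disjoint.

The measure $\nu=\sum h_{xy}^q\,\mu_{xy}$, summed over consecutive nodes, is finite and has no atoms. Let $F$ be a compact set containing no node of $\gamma_i$, and let $B$ be a ball of small radius $r$ centered in $F$. If $\gamma_i$ meets $B$, it has length at least $r$ in $2B$. Also $\mu_{xy}(2B)\lesssim r^Q$ for the nodes of $\gamma_i$, with a constant independent of $B$. By H\"older's inequality,
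\begin{equation}\label{hit}
\mathbb P(\gamma_i\text{ meets }B)\lesssim\nu(2B)^{1/q}.
\end{equation}
In particular each path almost surely avoids the nodes of the other.

If $F$ contains no nodes at all, cover it by balls $B$ of radius $r$ whose doubles have bounded overlap. By independence and \eqref{hit}, the probability that the paths meet in $F$ is at most a constant times
\[
\sum_B\nu(2B)^{2/q}\lesssim\nu(X)\max_B\nu(2B)^{2/q-1}.
\]
This tends to zero with $r$. Countably many such sets $F$ cover the complement of the nodes.
\end{proof}

\section{Sufficiency of the disjoint arcs property}\label{sec:suff}

In this section and the next, $X$ is a Peano continuum with the disjoint arcs property. We give it a geodesic metric $d$ and embed it isometrically in a normed space $E$.

\begin{definition}
A map $f$ from $X$ to a smooth domain $Y$ is \emph{$\delta$-monotone} if $f(X)$ is $\delta$-dense in $Y$ and any $x,x'\in X$ are joined by a path $\gamma$ with
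\[
\diam f(\gamma)\le d_Y(f(x),f(x'))+\delta.
\]
\end{definition}

We will produce $\delta$-monotone maps to terms of an admissible sequence which become more and more nearly injective. Near injectivity is recorded by an approximate left inverse $c:Y\to E$.

\subsection{The two building blocks}
The first spreads $X$ through a domain without losing the approximate inverse.

\begin{proposition}[Filling]\label{fill}
Let $Y$ be a smooth domain, and let $f:X\to Y$ and $c:Y\to E$ satisfy $\|c(f(x))-x\|<\eps$ for all $x$. Suppose that for every map $\iota:G\to Y$ of a graph there are a map $\gamma:G\to X$ and a homotopy $H$ in $Y$ from $f\circ\gamma$ to $\iota$ with
\begin{equation}\label{lift}
\|c(H(s,t))-\gamma(s)\|<\eps\quad\text{for all }s,t.
\end{equation}
Then for every $\delta>0$ there is a $\delta$-monotone $g:X\to Y$ with $\|c(g(x))-x\|<12\eps$ for all $x$.
\end{proposition}

The second removes a set of codimension two so that the remainder retracts onto a given polyhedron, with no new loops.

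\begin{proposition}[Carving]\label{carve}
For $N\ge5$ there is a constant $C_N$ with the following property. Let $A\subset\R^N$ be a compact PL $N$-manifold and $K\subset\Int A$ a compact polyhedron of dimension at most $N-3$. Suppose that
\begin{enumerate}
\item[(A1)] every point of $A$ is joined to $K$ by a path in $A$ of diameter at most $\delta$,
\item[(A2)] points of $K$ at distance $\ell\le C_N\delta$ are joined by a path in $K$ of diameter at most $2\ell+\delta$,
\item[(A3)] every loop in $A$ of diameter $\ell\le C_N\delta$ bounds a singular disc in $A$ of diameter at most $3\ell+\delta$.
\end{enumerate}
Then for every $\zeta>0$ there are a triangulation $\cS$ of $A$, a subcomplex $P$ of dimension at most $N-2$ missing $K$, and a retraction $\rho$ of $\Omega=\Int A\setminus P$ onto $K$, such that
\begin{enumerate}
\item[(i)] $|\rho(y)-y|=O(\delta)$ for all $y\in\Omega$,
\item[(ii)] $\rho$ varies by less than $\zeta$ on each open simplex of $\cS$ in $\Omega$,
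\item[(iii)] every map of a graph into $\Omega$ is homotopic in $\Omega$ to a map into $K$, with $\rho$ varying by less than $\zeta$ along each track.
\end{enumerate}
\end{proposition}

We assume these propositions for the rest of the section.

\subsection{The inductive step}

\begin{lemma}\label{step}
Let $n=\dim X<\infty$ and $N\ge\max\{5,2n+1\}$. Let $Y\subset\R^N$ be the last term of a finite admissible sequence. There is $\delta(Y)>0$ with the following property. If $f:X\to Y$ is $\delta$-monotone, $\delta<\delta(Y)$ and $\eps>0$, then the sequence has a finite prolongation, ending with $Y'$ say, and there is a map $c:Y'\to E$, such that for every $\delta'>0$ some $\delta'$-monotone $g:X\to Y'$ satisfies
\[
|g(x)-f(x)|\le C_1\delta,\qquad\|c(g(x))-x\|<\eps\qquad(x\in X).
\]
Here $C_1$ depends only on $N$.
\end{lemma}

\begin{proof}
Choose $\eta<\eps/50$ such that $f$ varies by less than $\delta$ on sets of diameter at most $50\eta$. Take $A$ and $\psi$ from Lemma \ref{poly}, and push $\psi\circ f$ slightly inward to a map $\tilde f:X\to\Int A$.

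Take a fine finite cover $\{U_v\}$ of $X$ by nonempty connected open sets of diameter less than $\eta$, with each point in at most $n+1$ of them. Such a cover is obtained from any fine open cover of this multiplicity by passing to components. Choose $x_v\in U_v$. Let $K$ be the nerve, and let $\kappa:X\to K$ be given by a partition of unity whose $v$th function is positive exactly on $U_v$. Then $\kappa(U_v)$ lies in the open star $\St(v)$.

As $N\ge2n+1$, we can embed $K$ in $\Int A$ by placing each vertex $v$ in general position near $\tilde f(x_v)$. If the cover is fine enough, the simplices have diameter less than $\delta$, the segments $[\kappa(x),\tilde f(x)]$ lie in $\Int A$, and
\[
|v-f(x_v)|<2\delta,\qquad|\kappa-f|<2\delta.
\]
Let $J:K\to E$ be affine on simplices with $J(v)=x_v$. Then
\begin{equation}\label{J}
\|J(\kappa(x))-x\|<\eta,\qquad\|J(y)-x_v\|<2\eta\quad\text{for }y\in\St(v).
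\end{equation}

If $\delta(Y)$ is small, (A1)--(A3) hold with $30\delta$ in place of $\delta$. For (A1) we use the density of $f(X)$ and transfer short paths by $\psi$. For (A3) we move the loop to $Y$, cone it off in $\R^N$, and apply $\psi\circ\Pi$. For (A2), given points of $\St(v)$ and $\St(v')$, we join $x_v$ to $x_{v'}$ by $\delta$-monotonicity, apply $\kappa$, and complete the path inside the two stars.

Since $n\le N-3$, we may apply Proposition \ref{carve}. We take $\zeta$ so small that $J$ varies by less than $\eta$ on sets of diameter $3\zeta$. Lemma \ref{poly} then provides $M$, $r$ and $\Phi$. Put
\[
Y'=\Phi(M),\qquad f'=\Phi\circ\kappa,\qquad c=J\circ\rho\circ\Phi^{-1}.
\]
We check the hypotheses of Proposition \ref{fill} for $f'$ and $c$, with $4\eta$ in place of $\eps$. The first follows from \eqref{J}.

Let $\iota:G\to Y'$ be given. Deform $\Phi^{-1}\circ\iota$ to a map $\iota_1:G\to K$ by (iii), and compose this homotopy with $r$. The result lies in $M$ and has the same ends. By (ii), $\rho$ varies by less than $3\zeta$ along its tracks, so $J\circ\rho$ varies by less than $\eta$.

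Subdivide $G$ so that $\iota_1$ maps each edge $e$ into a star $\St(v_e)$. For a vertex $s$ of $G$, choose $\gamma(s)$ in the intersection of all $U_v$ with $\iota_1(s)\in\St(v)$. This intersection is nonempty because $K$ is the nerve. Extend $\gamma$ over each edge $e$ by a path in $U_{v_e}$. The segment from $\kappa(\gamma(s))$ to $\iota_1(s)$ lies in $\St(v_e)$ for each edge $e$ at $s$. As stars are contractible, these segments extend to a homotopy from $\kappa\circ\gamma$ to $\iota_1$ which keeps each $e$ in $\St(v_e)$. Join the two homotopies and apply $\Phi$. By \eqref{J}, the result satisfies \eqref{lift} with $4\eta$.

Proposition \ref{fill} gives a $\delta'$-monotone $g$ with $\|c(g(x))-x\|<48\eta<\eps$. Finally, let $y=\rho(\Phi^{-1}(g(x)))$ lie in $\St(v)$. Then $d(x,x_v)<50\eta$ by \eqref{J}, so $|f(x)-f(x_v)|<\delta$. Also $|f(x_v)-y|<3\delta$, and $|y-g(x)|=O(\delta)$ by (i).
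\end{proof}

\subsection{Proof that (b) implies (c) in Theorem \ref{thmA}}
First let $N\ge5$. Let $Y^0$ be the closed unit ball and $\delta_0<\delta(Y^0)$. Proposition \ref{fill}, with $f$ and $c$ constant and $\eps$ large, gives a $\delta_0$-monotone map $f_0:X\to Y^0$.

Suppose $f_k:X\to Y^k$ is $\delta_k$-monotone, with $\delta_k<\delta(Y^k)$. Apply Lemma \ref{step} with $\eps=2^{-k}$ to get $Y^{k+1}$ and $c$. Choose $a_k>0$ such that $\|c(y)-c(y')\|<2^{-k}$ whenever $|y-y'|<a_k$. Only now choose
\[
0<\delta_{k+1}<\min\{\delta(Y^{k+1}),\ \delta_k/2,\ a_k/(8C_1)\},
\]
and let $f_{k+1}$ be the $\delta_{k+1}$-monotone map given by the lemma. Then
\begin{equation}\label{sep}
d(x,x')\ge3\cdot2^{-k}\quad\Longrightarrow\quad|f_{k+1}(x)-f_{k+1}(x')|\ge a_k.
\end{equation}

The maps $f_k$ converge uniformly to a map $f$ with $|f-f_{k+1}|\le2C_1\delta_{k+1}<a_k/4$. By \eqref{sep}, $f$ is injective. Its image lies in $Y_\infty=\bigcap_kY^k$, and it equals $Y_\infty$ because $f_k(X)$ is $\delta_k$-dense in $Y^k$. So $X$ is homeomorphic to $Y_\infty$, which is a Poincar\'e set by Proposition \ref{poincare}.

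It remains to treat $n=1$ and $N\in\{3,4\}$. Here $X$ is the Menger curve. Apply Lemma \ref{poly} repeatedly with $\delta\to0$, taking for $P$ the dual $(N-2)$-skeleton of a triangulation of $A$ of mesh less than $\delta$. The complement of $P$ retracts to the $1$-skeleton by a map moving points less than $\delta$. So the resulting Poincar\'e set admits maps to graphs with arbitrarily small fibers, and has dimension one. By Proposition \ref{necessity} and subsection \ref{subsec:top} it is a Menger curve. \qed

\section{Filling a domain: the proof of Proposition \ref{fill}}\label{sec:fill}

Call a closed set $Z\subset X$ \emph{thin} if the paths missing $Z$ are dense in $C([0,1],X)$. A thin set is nowhere dense. A path with endpoints off $Z$ can then be approximated by paths which miss $Z$ and have the same endpoints, by appending short geodesics.

\begin{lemma}\label{thin}
Every map of a graph $G$ without isolated vertices into $X$ can be uniformly approximated by embeddings with thin image.
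\end{lemma}

\begin{proof}
Let $G^*$ be the disjoint union of $G$ and countably many copies of $[0,1]$. With the compact-open topology, $C(G^*,X)$ is completely metrizable. Let $I,I'$ be disjoint closed subarcs of edges of $G^*$. The maps under which $I$ and $I'$ have disjoint images form an open set. It is dense by the disjoint arcs property, since a small perturbation on $I\cup I'$ extends to $G^*$ by inserting short geodesics. Countably many pairs $I,I'$ separate the points of $G^*$.

Also, for each nonempty set in a countable base of $C([0,1],X)$, the maps whose restriction to some copy of $[0,1]$ lies in that set form a dense open set. By Baire's theorem, a dense set of maps is injective on $G^*$ and restricts to a dense sequence of paths on the copies of $[0,1]$. Restrict such a map to $G$.
\end{proof}

The next lemma lets $X$ imitate the space obtained by attaching a wall along a thin graph. We give $X\times[0,1]$ the maximum metric.

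\begin{lemma}\label{wall}
Let $Z\subset X$ be a thin embedded graph, and put $\widehat X=(X\times\{0\})\cup(Z\times[0,1])$. For every $\eta\in(0,1)$ there are $\theta\in(0,\eta)$ and a map $h:X\to[0,1]$ such that the set $X_h=\{(x,h(x)):x\in X\}$ satisfies:
\begin{enumerate}
\item[(1)] $X_h$ is within Hausdorff distance $\theta/4$ of $\widehat X$,
\item[(2)] points of $X_h$ at distance at most $\theta$ are joined by a path in $X_h$ of diameter less than $\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\theta<\eta/20$ such that points of $Z$ at distance at most $3\theta$ are joined in $Z$ by a path of diameter less than $\eta/4$. Write $z=\dist(\cdot,Z)$.

Let $d(x,y)\le\theta$ and $a=\max\{z(x),z(y)\}$. We join $x$ to $y$ by a path of diameter less than $\eta/2$ as follows. If $a>\theta$ we use a geodesic, along which $z<2a$. If $a\le\theta$ we go by geodesics to nearest points of $Z$ and join these in $Z$; along this path $z\le a$. When $x,y\notin Z$, we can perturb the path to miss $Z$, keeping $z<2a$ and the diameter bound. With short geodesics appended, the same path serves all nearby pairs. By compactness, for each $r>0$ there is $r'\in(0,r/2)$ such that, whenever $z(x),z(y)\ge r$, the path can be chosen with
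\begin{equation}\label{shell}
r'<z<2a.
\end{equation}

Choose $r_0<\theta/8$ so small that each point of $Z$ is within $\theta/8$ of a point where $z\ge r_0$. Put $r_{i+1}=r_i'$ and fix an integer $m>20/\eta$. Let $h=\varphi\circ z$, where $\varphi:[0,\infty)\to[0,1]$ is continuous and nonincreasing, with $\varphi(r_i)=i/m$ for $0\le i\le m$. On a geodesic from $Z$ to $\{z\ge r_0\}$ the function $h$ takes every value in $[0,1]$. Since $h=0$ where $z\ge r_0$, this gives (1).

For (2), suppose also that $|h(x)-h(y)|\le\theta$. If $z(x)<r_m$ or $z(y)<r_m$, both heights are at least $1-\theta$ and $a<r_0$. So $h\ge1-\theta$ along the unperturbed path through $Z$. Otherwise use \eqref{shell} with the largest $r_i$ not exceeding $z(x)$ and $z(y)$. Since $r_{i+1}<r_i/2$ for all $i$, the values of $h$ on this path stay within $2/m$ of the interval between $h(x)$ and $h(y)$. In both cases the path lifts to a path in $X_h$ of diameter less than $\eta$.
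\end{proof}

\begin{proof}[Proof of Proposition \ref{fill}]
Let $\sigma>0$ be small compared with $\delta$ and with the scale on which $\Pi$ is defined and $d_Y$ is at most twice the Euclidean distance. Assume also that $c$ varies by less than $\eps$ on sets of diameter $20\sigma$. Let $V\subset Y$ be finite and $\sigma$-dense for $d_Y$. Let $G$ be the graph on $V$ in which $u,v$ are adjacent when $d_Y(u,v)\le3\sigma$, and let $\iota:G\to Y$ send edges to geodesics. Every path in $Y$ can be followed, at distance at most $5\sigma$, by the image of a path in $G$.

\smallskip\noindent\textbf{Step 1: placing $G$ in $X$.}
Take $\gamma$ and $H$ from \eqref{lift}. Approximate $\gamma$ by an embedding $w$, and precede $H$ by a short homotopy from $f\circ w$ to $f\circ\gamma$. Then \eqref{lift} holds with $w$ in place of $\gamma$. Together, $f$ and $H$ define a map $F_0$ from $(X\times\{0\})\cup(w(G)\times[0,1])$ to $Y$ with $\|c(F_0(x,t))-x\|<\eps$. By Tietze's theorem and $\Pi$, it extends with the same bound to a neighborhood in $X\times[0,1]$.

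Put $f_1(x)=F_0(x,\chi(x))$, where $\chi$ equals $1$ on $w(G)$ and vanishes off a small neighborhood of it. Then
\[
f_1\circ w=\iota,\qquad\|c(f_1(x))-x\|<\eps.
\]

\smallskip\noindent\textbf{Step 2: connecting every point to $w(G)$.}
Choose finitely many points $x_i$ such that each point of $X$ is joined to one of them by a path whose $f_1$-image has diameter less than $\sigma$. For each $i$ pick $v\in V$ within $\sigma$ of $f_1(x_i)$. Applying $c$ shows that $d(w(v),x_i)<3\eps$.

Define $\gamma_i:[-1,1]\to X$ as follows. On $[0,1]$ it is a geodesic from $w(v)$ to $x_i$; call its $f_1$-image $\alpha_i$. On $[-1,0]$ it is a path in $w(G)$, chosen so that
\[
|f_1(\gamma_i(s))-\alpha_i(|s|)|\le5\sigma\qquad(-1\le s\le1).
\]
Applying $c$ again, we get $\|c(\alpha_i(s))-x_i\|<4\eps$ and $d(\gamma_i(s),x_i)<6\eps$ for all $s$.

By Lemma \ref{thin}, approximate the $\gamma_i$ by disjoint arcs $w_i$ with thin union $Z$. Do this so closely that $d(w_i(s),\gamma_i(s))<\eps$ and these two points are joined by a path whose $f_1$-image has diameter less than $\sigma$. Define $F:\widehat X\to Y$ by $F(x,0)=f_1(x)$ and
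\[
F(w_i(s),t)=\Pi\bigl(\alpha_i(\max\{|s|,t\})+f_1(w_i(s))-\alpha_i(|s|)\bigr).
\]
The latter point is within $12\sigma$ of $\alpha_i(\max\{|s|,t\})$. Hence $\|c(F(x,t))-x\|<12\eps$ on $\widehat X$.

We claim that each point of $\widehat X$ is joined to $w(V)\times\{0\}$ by a path whose $F$-image has diameter $O(\sigma)$. From $(w_i(s),t)$, follow the arc on which $\max\{|s|,t\}$ keeps its value $\ell$, down to $(w_i(-\ell),0)$. Then pass to $\gamma_i(-\ell)\in w(G)$, and along an edge to a vertex. From $(x,0)$, first go to some $x_i=\gamma_i(1)$, then to $w_i(1)$, and continue as before. This proves the claim.

Following a geodesic of $Y$ inside $w(G)$, we conclude that any $p,p'\in\widehat X$ are joined by a path whose $F$-image has diameter at most $d_Y(F(p),F(p'))+O(\sigma)$.

\smallskip\noindent\textbf{Step 3: returning to $X$.}
Extend $F$ to the closed $3\eta$-neighborhood of $\widehat X$. Take $\eta$ so small that the bound $12\eps$ persists and $F$ varies by less than $\sigma$ on sets of diameter $3\eta$. Let $\theta$ and $h$ be given by Lemma \ref{wall}, and put $g(x)=F(x,h(x))$. By (1), $g(X)$ is $O(\sigma)$-dense.

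Given two points of $X_h$, choose $p,p'\in\widehat X$ within $\theta/4$ of them and join these as in Step 2. Sample that path at spacing $\theta/4$, move the samples to $X_h$ by (1), and connect them by (2). Projecting to $X$ gives a path whose $g$-image lies within $\sigma$ of the $F$-image of the original path. Thus $g$ is $O(\sigma)$-monotone.
\end{proof}

\section{Carving a domain: the proof of Proposition \ref{carve}}\label{sec:carve}

We first remove a dual skeleton. This gives a retraction to $K$ but creates unwanted loops. We then reroute the removed set so that these loops bound discs. In this section \emph{small} means of diameter $O(\delta)$, and $C_N$ is taken larger than the implied constants where (A2) and (A3) are used. \emph{Tiny} means less than any fraction of $\zeta$ prescribed in advance.

\smallskip\noindent\textbf{Step 1: a first retraction.}
Let $\cT$ be a triangulation of $A$ of mesh less than $\delta$ with $K$ as a subcomplex. Let $L$ be the union of $K$ and the $1$-skeleton. In the barycentric subdivision, let $P_0$ be the subcomplex spanned by the barycenters of simplices not in $L$. Those simplices have dimension at least two, so $\dim P_0\le N-2$. Every simplex of the subdivision is the join of a face in $L$ and a face in $P_0$, either of which may be empty. Sliding along join segments gives a strong deformation retraction $p_t$ of $A\setminus P_0$ onto $L$, with $p_1\circ p_t=p_1$.

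There is a forest $T$ in the $1$-skeleton which contains all vertices, and each of whose trees is small and meets $K$ in exactly one vertex, its root. To see this, use (A1) to join each vertex to $K$ by a simple edge path of diameter at most $3\delta$. Tile $\R^N$ by cubes of side $3\delta$, colored periodically with $5^N$ colors, and list the vertices in order of color. Start with the vertices of $K$, and add each path in turn up to its first point in the forest already built. The route from a point to its root runs through paths belonging to earlier and earlier vertices. Consecutive ones among these vertices are within $6\delta$, so if they have the same color they lie in the same cube. Thus at most $5^N$ cubes occur, and the route is small.

Call an edge $e$ of $\cT$ \emph{free} if it lies in neither $K$ nor $T$. By (A2), the roots of its endpoints are joined by a small PL path $w_e:[0,1]\to K$. Define $\rho_0:L\to K$ to fix $K$, to send each tree to its root, and to send each free edge $e$ along $w_e$. Extend it to $A\setminus P_0$ by composing with $p_1$. Then $\rho_0$ moves points by $O(\delta)$ and is constant on the tracks of $p_t$.

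Subdivide $L$ finely and take joins with the simplices of $P_0$. This gives a triangulation $\cT_1$ of $A$ such that $\rho_0$ has tiny oscillation on each open simplex outside $P_0$.

\smallskip\noindent\textbf{Step 2: discs and boxes.}
Form a complex $\widehat L$ by attaching to $L$ one square $[0,1]^2$, with coordinates $(s,t)$, for each free edge $e$. Its top is attached along $e$, its bottom along $w_e$, and its sides along the two paths in $T$. On the boundary of the square, $\rho_0$ equals $w_e(s)$. By (A3), the inclusion of $L$ extends to a map $\Delta:\widehat L\to A$ under which each square has small image.

Inside each square choose a concentric closed square $R=R_e$ which nearly fills it. We arrange that $\Delta$ maps the closed annulus around $R$ into $A\setminus P_0$, and that $\rho_0\circ\Delta$ is at tiny distance from $w_e(s)$ there. As $K$ is a neighborhood retract, we can also arrange that $\rho_0\circ\Delta|_{\partial R}$ extends to a map $\rho_e:R\to K$ at tiny distance from $w_e(s)$. These properties survive slight perturbations of $\Delta$.

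Let $D=[-1,1]^{N-2}$. After such a perturbation, fixed on $L$, we may assume that there are disjoint small PL embedded boxes $B_e=R_e\times D$ in $\Int A$ such that
\begin{itemize}
\item $\Delta^{-1}(B_e)=R_e$, and $\Delta$ identifies $R_e$ with $R_e\times\{0\}$,
\item each open simplex of $\cT_1$ meets $B_e$ in the product of a subset of $R_e$ with $D$.
\end{itemize}
Indeed, $2+2<N$ and $2+\dim L<N$. So by general position $\Delta$ can be made PL and injective on slightly larger closed squares, with their images in $\Int A$ and missing the image of the rest of $\widehat L$. Take thin product neighborhoods of these discs. Triangulate $R_e\times D$ so that the projection to $D$ is simplicial and the traces of the simplices of $\cT_1$ are subcomplexes. Then slide $R_e$ to a nearby fiber over the interior of a top-dimensional simplex, and use the product structure from subsection \ref{subsec:top}.

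In particular $P_0\cap B_e=F_e\times D$ for a finite set $F_e\subset\Int R_e$. Moreover, for $(u,z)\in B_e\setminus P_0$, the value $\rho_0(u,z)$ changes by a tiny amount when $z$ varies.

\smallskip\noindent\textbf{Step 3: rerouting $P_0$.}
Write $|z|$ for the maximum norm on $D$. Let $o$ be the center of the three-dimensional box $R_e\times[0,1]$, and let $\Sigma_e$ consist of $o$ and the segments from $o$ to $F_e\times\{1\}$. Put
\[
P=\Bigl(P_0\setminus\bigcup_e\Int B_e\Bigr)\cup\bigcup_e\{(u,z)\in B_e:(u,|z|)\in\Sigma_e\}.
\]
The new pieces have dimension at most $1+(N-3)$. So $P$ is a compact polyhedron of dimension at most $N-2$, and it misses $\Delta(\widehat L)$.

Moving radially away from $o$ deforms $(R_e\times[0,1])\setminus\Sigma_e$ onto $\partial(R_e\times[0,1])\setminus(F_e\times\{1\})$. Lift this deformation to $B_e\setminus P$ by keeping $z/|z|$ fixed. The lift is continuous at $z=0$ because the bottom face is fixed. We obtain a strong deformation retraction $q_t$, with $q_1\circ q_t=q_1$, of $A\setminus P$ onto
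\[
W\cup\bigcup_eR_e,\qquad\text{where}\quad W=A\setminus\Bigl(P_0\cup\bigcup_e\Int B_e\Bigr).
\]
Let $\rho$ equal $\rho_0$ on $W$ and $\rho_e$ on $R_e$, and extend it to $A\setminus P$ by composing with $q_1$. It is a retraction onto $K$, and (i) holds since the boxes are small.

For (ii), cut the bottom of $R_e\times[0,1]$ into triangles on which $\rho_e$ has tiny oscillation. Cut the top and sides according to the open simplex of $\cT_1$ containing $(u,0)$. Cone these pieces from $o$ and pull them back to $B_e\setminus P$. Together with the traces of the open simplices of $\cT_1$ on $W$, this covers $A\setminus P$ by finitely many sets. Each is a finite union of open simplices, and $\rho$ has tiny oscillation on each. Any triangulation $\cS$ compatible with them and with $P$ satisfies (ii).

\smallskip\noindent\textbf{Step 4: proof of (iii).}
We move a given map of a graph $G$ into $K$ in four stages. In each, $\rho$ varies by a tiny amount along the tracks.

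(1) Apply $q_t$, and then make the map PL by a very short homotopy. After subdivision, $G$ is the union of a subgraph $G_1$ mapped into $W$ and a subgraph $G_2$ mapped into $\bigcup R_e$. They share only vertices, and these are mapped into $\bigcup\partial R_e$.

(2) Drag each common vertex across the annulus to $L$. Now $G_1$ is still mapped into $W$, the map on $G_2$ factors through the squares of $\widehat L$, and $G_1\cap G_2$ is mapped into $L$.

(3) Deform $G_1$ into $L$ by $p_t$. This fixes $G_1\cap G_2$ and keeps $\rho_0$ constant on tracks. The homotopy may enter the open boxes, so we correct it. Let $R_e'\subset\Int R_e$ be a concentric closed square which nearly fills $R_e$ and contains $F_e$ in its interior. Since $2+2<N$, a very small perturbation inside the open boxes makes the homotopy miss each $R_e'\times\{0\}$. Let $u'$ be the point of $R_e'$ nearest to $u$, and push $(u,z)$ to $\partial B_e$ along the ray from $(u',0)$. This retracts $B_e\setminus(R_e'\times\{0\})$ onto $\partial B_e$ and preserves the complement of $F_e\times D$. It changes $u$ only within the thin annulus $R_e\setminus R_e'$, and by very little. By Step 2 it therefore changes $\rho_0$ by a tiny amount. The corrected homotopy has the same ends and lies in $W$, where $\rho=\rho_0$.

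(4) The whole map now factors through $\Delta:\widehat L\to A\setminus P$. The interior of a free edge meets only its own square. So we can deform each square onto its bottom and sides, changing $s$ as little as we wish, and then contract the trees to their roots. On each square $\rho\circ\Delta$ is at tiny distance from $w_e(s)$, and on each tree it is constant.

The combined homotopy has compact image in $A\setminus P$, and both of its ends lie in $\Int A$. A very short push off $\partial A$ moves it into $\Omega$. This proves (iii). \qed

\section{Planar continua and boundaries of hyperbolic groups}\label{sec:planar}

\subsection{Proof of Theorem \ref{thmB}}
The conditions are necessary by section \ref{sec:prelim}. Conversely, let $X\subset\R^2\subset\Sph^2$ be a Peano continuum without local cut points. Its complementary components $U_0,U_1,\dots$ are Jordan domains, and their diameters tend to zero if there are infinitely many \cite[Chapter VI]{Wh}. Their closures are disjoint, since a common point would be a local cut point.

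Let $X_k$ be obtained from $X$ by collapsing each $\partial U_i$, $i>k$, to a point. By Moore's theorem \cite{Mo}, collapsing the discs $\overline{U_i}$, $i>k$, in $\Sph^2$ gives a sphere. Hence $X_k$ is a sphere with $k+1$ holes.

We construct an admissible sequence in $\R^2$ and homeomorphisms $\phi_k:X_k\to Y_k$, starting with any $\phi_0$. Given $\phi_k$, let $y\in\Int Y_k$ be the image of $\partial U_{k+1}$. The point $y$ is a core, and we put $Y_{k+1}=Y_k(\{y\},t_k)$ with $t_k$ small. The preimage of $\overline B(y,2t_k)$ in $X_{k+1}$ is a closed annulus, by the Schoenflies theorem. So $\phi_k$, restricted to the outside of that annulus, extends to a homeomorphism $\phi_{k+1}:X_{k+1}\to Y_{k+1}$.

If there are finitely many $U_i$, the process ends with a homeomorphism from $X$. Otherwise, the induced surjections $f_k:X\to Y_k$ satisfy $|f_{k+1}-f_k|\le4t_k$, and their fibers have diameter less than some $\eta_k\to0$. By compactness there is $a_k>0$ with $|f_k(x)-f_k(x')|\ge a_k$ whenever $|x-x'|\ge\eta_k$. Choose the radii so that $\sum_{i\ge k}4t_i<a_k/4$ for all $k$. Then $f_k$ converges to a homeomorphism onto $Y_\infty$. Proposition \ref{poincare} applies in both cases. \qed

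\subsection{Proof of Corollary \ref{corC}}
Necessity again follows from section \ref{sec:prelim}. Suppose that the boundary $X$ is connected and has no local cut points. It is finite-dimensional, and it is locally connected by Bestvina and Mess \cite{BM}. If no nonempty open subset is planar, then \cite{KP} and Theorem \ref{thmA} apply.

Otherwise let $U\subset X$ be a nonempty open set embedded in $\R^2$. If $U$ contains an open disc, then $X$ is homeomorphic to $\Sph^2$ \cite[Theorem 4.4]{KB}. If not, then $\dim U\le1$. The translates of $U$ cover $X$, so $\dim X=1$. By Kapovich and Kleiner \cite{KK}, a connected one-dimensional boundary without local cut points is a Sierpi\'nski carpet or a Menger curve. Theorems \ref{thmB} and \ref{thmA} cover these two cases. \qed

\end{document}
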